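\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{st}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\pf}[1][Proof]{\par\smallskip\noindent{\it #1.}\ }
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Reconstruction of Piecewise Lipschitz Conductivities\\ from Local Boundary Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension $n\ge3$, a conductivity that is Lipschitz away from finitely many Lipschitz interfaces is determined by the Dirichlet-to-Neumann map localized to any open part of the boundary. It can be recovered by a convergent variational procedure. The interfaces and the surrounding medium are both unknown, and no jump condition is required.

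\noindent AMS: 35R30
\end{abstract}

\section{Introduction and statement of the results}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain and let $\Gamma\subset\partial\Omega$ be nonempty and open. All functions are real. A conductivity is always subject to
\begin{equation}\tag{C}
\gamma\in L^\infty(\Omega),\qquad \operatorname{ess\,inf}\gamma>0 .
\end{equation}
For $f\in H^{1/2}(\partial\Omega)$ let $u_f\in H^1(\Omega)$ solve $\nabla\cdot\gamma\nabla u_f=0$ with trace $f$. The Dirichlet-to-Neumann map is given by $\la\Lambda_\gamma f,g\ra=\int_\Omega\gamma\nabla u_f\cdot\nabla u_g\,dx$. Our data are the numbers $\la\Lambda_\gamma f,f\ra$ for $f$ in
\[
\cD(\Gamma)=\{f\in H^{1/2}(\partial\Omega)\mid\operatorname{supp}f\subset\Gamma\}.
\]

Ikehata \cite{Ik} treated an inclusion $D$ in a \emph{known} medium $\gamma_0$. For $n=3$ he takes $\partial\Omega$ connected and $\gamma_0$ positive and Lipschitz on $\overline\Omega$, and he assumes
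\begin{equation}\tag{CI}
\left\{\begin{array}{l}
\text{$D$ is open with Lipschitz boundary, $\overline D\subset\Omega$, and $\Omega\setminus\overline D$ is connected;}\\
\text{$\gamma=\gamma_0$ a.e.\ in $\Omega\setminus\overline D$;}\\
\text{near each point of $\partial D$, one of $\pm(\gamma-\gamma_0)$ has a positive lower bound in $D$.}
\end{array}\right.
\end{equation}
His main theorem recovers $D$ and $\gamma|_D$ from the data if $\gamma|_D\in W^{2,p}(D)$, $2p>n$.

We drop the knowledge of $\gamma_0$, the jump condition and the connectedness. We consider
\begin{equation}\tag{PL}
\left\{\begin{array}{l}
\text{$\gamma=a_11_{D_1}+\dots+a_N1_{D_N}$ a.e.\ in $\Omega$, where each $a_m$ is Lipschitz on $\R^n$}\\
\text{and each $D_m\subset\R^n$ is a bounded open set with Lipschitz boundary.}
\end{array}\right.
\end{equation}
The number $N$, the sets $D_m$ and the functions $a_m$ are all unknown. Our main result is

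\begin{st}{Main Theorem.}
There is a sequence $\{f_l\}$ in $\cD(\Gamma)$, depending only on $\Omega$ and $\Gamma$, with the following property. Every $\gamma$ satisfying {\rm(C)} and {\rm(PL)} is uniquely determined in this class by the numbers $\la\Lambda_\gamma f_l,f_l\ra$, $l=1,2,\dots$, and is reconstructed from them as a limit in $L^1(\Omega)$.
\end{st}

\noindent{\it Remark.} The sets $D_m$ may be nested, overlap, or meet $\partial\Omega$. The jump across an interface may change sign or vanish on any part of it. The class contains all Lipschitz conductivities. Unlike the procedure of \cite{Ik}, ours is variational and is not an explicit formula. We do not treat $n=2$.

\medskip
Isakov \cite{Is} proved uniqueness for a $C^2$ inclusion in a known $C^2$ medium. Kohn--Vogelius \cite{KV} treated piecewise analytic conductivities. Monotonicity methods find the outer shape of very general inclusions in a known medium \cite{GH}. With data on all of $\partial\Omega$, the theorem of Sylvester--Uhlmann \cite{SU} has been extended to Lipschitz conductivities \cite{CR,CGR}, to $W^{1,n}$ \cite{Ha,CJLT1}, and for $n=3$ to H\"older exponents above $0.8146\ldots$ \cite{Li}. None of these three classes allows a jump across a hypersurface. Some structure is needed, since uniqueness fails under (C) alone for $n=3$ \cite{O2}.

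For an arbitrary $\Gamma$, the linearized problem was solved in \cite{DKSU}; see also \cite{UW}. The closest earlier work is the preprint of OpenAI \cite{O1}. It proves uniqueness for $C^\infty$ metrics, and hence for $\gamma\in C^\infty(\overline\Omega)$ on smooth domains. Its method has been applied to potentials in \cite{CJLT2}, and to local fundamental kernels of smooth metrics in \cite{PL}. To our knowledge the Main Theorem is new for Lipschitz $\gamma$ without interfaces, and it is new for piecewise smooth $\gamma$ even when $\Gamma=\partial\Omega$.

We now describe the steps of the proof. Let $G_j(x,y)$ be the Dirichlet Green function of $-\nabla\cdot\gamma_j\nabla$ in $\Omega$, and write $G_j$ also for the operator with this kernel.

\medskip\noindent{\bf Definition (Matching).} Two conductivities \emph{match} on an open set $U\subset\Omega$ if $\gamma_1=\gamma_2$ a.e.\ in $U$ and $G_1=G_2$ on $U\times U$.

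\medskip In Section 2 we prove

\begin{st}{Theorem A.}
Let $\gamma_1,\gamma_2$ satisfy {\rm(C)} and be locally Lipschitz in a domain $V\subset\Omega$. If they match on a nonempty open subset of $V$, then they match on $V$.
\end{st}

\noindent Nothing beyond (C) is assumed outside $V$. In Section 3 we cross the interfaces and obtain

\begin{st}{Theorem B.}
Let $\gamma_1,\gamma_2$ satisfy {\rm(C)} and {\rm(PL)}. If
\begin{equation}\label{data}
\la\Lambda_{\gamma_1}f,f\ra=\la\Lambda_{\gamma_2}f,f\ra\qquad\text{for all }f\in\cD(\Gamma),
\end{equation}
then $\gamma_1=\gamma_2$ a.e.\ in $\Omega$.
\end{st}

\noindent A function in $W^{2,p}(D)$ need not be Lipschitz. The next theorem covers such inclusions as well. It shows that for $n=3$ uniqueness holds in the whole class of \cite{Ik} with $\gamma_0$ unknown.

\begin{st}{Theorem C.}
For $j=1,2$ let $(D_j,\gamma_j)$ satisfy {\rm(C)} and {\rm(CI)} with a positive Lipschitz background $\gamma_{0,j}$. Then \eqref{data} implies $D_1=D_2$ and $\gamma_1=\gamma_2$ a.e.\ outside $D_1$. If moreover $n=3$, $\partial\Omega$ is connected and $\gamma_j|_{D_j}\in W^{2,p}(D_j)$, $2p>3$, then $\gamma_1=\gamma_2$ a.e.\ in $\Omega$.
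\end{st}

Section 4 gives the reconstruction. Sections 5 and 6 prove the two propositions on which Theorem A rests.

The scheme of the proof of Theorem A is that of \cite{O1}. One continues a mixed Green function towards the diagonal, estimates it on shrinking spheres by comparing the raising and lowering operators on spherical harmonics, and uses its flux to transfer solutions. That comparison has antecedents in tensor tomography \cite{PSU}. What we add is a form of the scheme that works for Lipschitz coefficients. Its main part is Proposition 2.3, an estimate that absorbs bounded first order terms in both variables. Lemma 3.3 is the singular solution argument of \cite{Is,Ik}. No uniqueness theorem quoted above is used, except that of \cite{Ik} for the last assertion of Theorem C.

\section{The mixed Green function and proof of Theorem A}

Under (C) the Green function is symmetric, and by \cite{GW}
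\begin{equation}\label{green}
0\le G_j(x,y)\le C|x-y|^{2-n},\qquad G_j(x,y)\ge c|x-y|^{2-n}\ \text{ if }2|x-y|\le\operatorname{dist}(y,\partial\Omega).
\end{equation}
Where $\gamma_j$ is Lipschitz we write
\[
L_j=\nabla\cdot\gamma_j\nabla=\gamma_j(\Delta+b_j\cdot\nabla),\qquad b_j=\nabla\log\gamma_j\in L^\infty .
\]
Since $L_ju=\Delta(\gamma_ju)-\nabla\cdot(u\nabla\gamma_j)$, the equation $L_ju=g$ makes sense for $u,g\in L^2_{\rm loc}$ and implies $u\in H^2_{\rm loc}$. If $g=0$, then $u\in W^{2,p}_{\rm loc}\subset C^1$ for $n<p<\infty$, with the usual interior estimates. Such solutions have the unique continuation property (UCP): on a domain, a solution that vanishes on a nonempty open subset is zero \cite[Chapter VIII]{Ho}.

\medskip\noindent{\bf Definition (Bisolution).} A function $F(x,y)\in L^2_{\rm loc}$ is a \emph{bisolution} if $L_1F=0$ in $x$ and $L_2F=0$ in $y$.

\medskip
A bisolution solves the conductivity equation in $\R^{2n}$ with coefficient $\gamma_1(x)\gamma_2(y)$. Hence it has the same regularity, and it has the UCP both jointly and in each variable. We write $z=y-x$ throughout.

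\begin{st}{Lemma 2.1.}
Let $\gamma_1=\gamma_2$ a.e.\ in a domain $U$ on which the conductivity equation has the UCP. If $\gamma_1,\gamma_2$ match on a nonempty open set $U_0\subset U$, then they match on $U$.
\end{st}
\pf For $g\in C_0^\infty(U)$ the function $(G_1-G_2)g$ solves the homogeneous equation in $U$. If $\operatorname{supp}g\subset U_0$, it vanishes on $U_0$, hence on $U$. By symmetry it then vanishes on $U_0$ for every $g\in C_0^\infty(U)$, hence again on $U$.\qed

Suppose that $\gamma_1,\gamma_2$ match on $B(a,\delta)$ and that $\overline{B(a,\delta/\epsilon)}\subset V$. Put $\iota(x)=a+\delta x/|x|^2$. Replace $\gamma_j$ by $(\delta/|x|^2)^{n-2}\gamma_j(\iota x)$ and $G_j$ by $G_j(\iota x,\iota y)$. The Dirichlet integral is preserved. So on $A=\{\epsilon<|x|<5\}$ we have
\begin{equation}\tag{M}
\left\{\begin{array}{l}
\text{$\gamma_j$ is positive and Lipschitz on $\overline A$;}\\
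\text{$G_j$ is symmetric, $|G_j(x,y)|\le C|x-y|^{2-n}$, and $L_jG_j(\cdot,y)=-\delta_y$ in $A$;}\\
\text{$\gamma_1=\gamma_2$ on $U=\{1<|x|<5\}$, and $G_1=G_2$ on $U\times U$.}
\end{array}\right.
\end{equation}
The region where the conductivities may be rough is now inside the ball $|x|\le\epsilon$.

\begin{st}{Proposition 2.2 (Mixed Green function).}
There is $\epsilon>0$, depending only on $n$, such that under {\rm(M)} there is a bisolution $F$ on $\{2/3<|x|<3/2,\ 0<|z|<1/8\}$ with $F=G_2$ for $|x|>1$.
\end{st}

\noindent The proof is in Section 5. It gives no bound as $z\to0$. The bound comes from the next estimate, which is proved in Section 6.

\begin{st}{Proposition 2.3 (Weighted estimate).}
Let $b_1,b_2$ be bounded vector fields, let $1/2\le s<1$, and put
\begin{equation}\label{r}
r=r(x)=\lambda^{-3}\exp\bigl(-\lambda(|x|^2-s^2)/2\bigr).
\end{equation}
There are $C$ and $\lambda_*$, depending only on $n$ and $\|b_j\|_\infty$, such that for $\lambda\ge\lambda_*$
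\[
\lambda\iint_{|z|>r}r^{n-4}|\nabla_yW|^2\le C\iint_{|z|>r}r^{n-4}\Bigl(|(\Delta_x+b_1(x)\cdot\nabla_x)W|^2+|(\Delta_y+b_2(y)\cdot\nabla_y)W|^2\Bigr)
\]
for all $W\in H^2(\R^{2n})$ with compact support in $\{s<|x|<3/2,\ |z|<\lambda^{-1/2}\}$.
\end{st}

\noindent Note that no condition is imposed on $W$ at $|z|=r$. Together the two propositions give

\begin{st}{Proposition 2.4.}
For a.e.\ $x$ with $0.99<|x|<1$ there are arbitrarily small $r>0$ such that
\begin{equation}\label{pole}
\int_{r<|z|<2r}|\nabla_yF(x,y)|^2\,dy\le r^{1-n}.
\end{equation}
\end{st}

\pf Put $\lambda_{j+1}=\lambda_j^2$, $s_0=3/4$ and $s_{j+1}=s_j+\lambda_j^{-1/2}$. Take $\lambda_0$ large, so that in particular $s_j\le0.9$ for all $j$. Set
\[
\mathcal R_j=\{s_j<|x|<5/4,\ \lambda_j^{-4}<|z|<1/10\},\qquad M_j=1+\|F\|_{L^2(\mathcal R_j)}<\infty .
\]
Fix $j$, and let $r$ be given by \eqref{r} with $\lambda=\lambda_j$, $s=s_j$. Let $r_*$ be its value on $|x|=1$.

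Take $W=\zeta(x)\theta(z)F$. Here $\zeta=1$ for $s+2/\lambda\le|x|\le1+1/\lambda$, and $\zeta$ is supported in $s+1/\lambda\le|x|\le1+2/\lambda$. Also $\theta=1$ for $|z|\le1/\lambda$, and $\theta$ is supported in $|z|\le2/\lambda$. Their derivatives of order $i$ are $O(\lambda^i)$. We further cut $W$ off near $z=0$ without changing it on $|z|>r$. On the support of $\zeta$ we have $r\ge e^{-3}r_*$.

On $|z|>r$, both expressions on the right in Proposition 2.3 are $O(\lambda^2(|F|+|\nabla F|))$. They vanish outside the three sets
\[
s+\tfrac1\lambda\le|x|\le s+\tfrac2\lambda,\qquad \tfrac1\lambda\le|z|\le\tfrac2\lambda,\qquad 1+\tfrac1\lambda\le|x|\le1+\tfrac2\lambda .
\]
On the first two, $|z|\ge e^{-3}\lambda^{-3}$, so Caccioppoli's inequality bounds the $H^1$ norm of $F$ by $C\lambda^3M_j$. On the third, $F=G_2$ and $|F|+|\nabla F|\le C|z|^{1-n}$. Hence, with constants independent of $j$,
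\begin{equation}\label{step}
\iint_{|z|>r}r^{n-4}|\nabla_yW|^2\le C\lambda^{10}M_j^2\,r_*^{-2}.
\end{equation}

Since $r_*\ge e^{-\lambda}$, Poincar\'e's inequality along rays in $z$ gives $\|W\|_{L^2(|z|>r)}\le e^{C\lambda}M_j$. For $|x|\ge s_{j+1}$ we have $r\le\lambda_{j+1}^{-4}$. So on $\mathcal R_{j+1}\setminus\mathcal R_j$ we have $|z|>r$, and either $F=W$ or $F=G_2$. It follows that $M_{j+1}\le e^{C\lambda_j}M_j$, and therefore $M_j\le C\exp(C\lambda_j^{1/2})$.

For $0.99<|x|<1$ we have $r^{5/4}\le r_*$, because $s\le0.9$. Thus \eqref{step} gives
\[
\int_{0.99<|x|<1}r^{n-1}\int_{r<|z|<2r}|\nabla_yF|^2\,dy\,dx\le C\lambda_j^{10}M_j^2\,r_*^{2/5}.
\]
This tends to zero, since $r_*\le e^{-c\lambda_j}$. Pass to a subsequence along which the integrand in $x$ tends to zero a.e.\qed

\pf[Proof of Theorem A] We first show that (M) implies $\gamma_1=\gamma_2$ for $|x|>0.99$. Let $2/3<|x|<3/2$ and let $u$ solve $L_2u=0$ near $x$. Define
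\[
Tu(x)=\int\gamma_2\,(u\nabla_yF-F\nabla u)\cdot\nabla\eta\,dy ,
\]
where $\eta$ is a cutoff with small support and $\eta=1$ near $x$. The vector field in the integral is divergence free for $y\ne x$, so $\eta$ is immaterial. Keeping $\eta$ fixed, we see that $L_1Tu=0$. For $|x|>1$, Green's formula gives $Tu=u$. Hence $T1=1$ on the whole shell, by the UCP.

Let $x$ and $r$ satisfy \eqref{pole}. Choose $\eta$ with $|\nabla\eta|\le C/r$ and $\nabla\eta$ supported in $r<|z|<2r$. Since $\int\gamma_2\nabla u\cdot\nabla\eta=0$, we may subtract from $F$ its mean over this annulus. As $u\in C^1$, Poincar\'e's inequality gives
\[
|Tu(x)-u(x)|=|T(u-u(x))(x)|\le Cr^{n/2}\|\nabla_yF\|_{L^2(r<|z|<2r)}\le Cr^{1/2}.
\]
So $Tu=u$ on $0.99<|x|<1$. There every local solution of $L_2u=0$ also solves $L_1u=0$, and thus $(b_1-b_2)\cdot\nabla u=0$ a.e.

On a ball of small radius $t$, the solution with boundary value $x_i$ has gradient $e_i+O(t)$, by scaling and the $W^{2,p}$ estimate. Hence $b_1=b_2$ a.e. So $\gamma_1/\gamma_2$ is constant on $0.99<|x|<5$, and the constant is $1$.

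Now return to $V$. Let $V_0$ be a component of the interior of $\{x\in V\mid\gamma_1=\gamma_2\}$ that contains a ball on which the conductivities match. By Lemma 2.1 they match on $V_0$. If $V_0\ne V$, choose $a\in V_0$ so close to $V\cap\partial V_0$ that $\delta=\operatorname{dist}(a,\partial V_0)$ satisfies $\overline{B(a,\delta/\epsilon)}\subset V$. The first part gives $\gamma_1=\gamma_2$ on $B(a,\delta/0.99)$. This contradicts the choice of $\delta$.\qed

\section{Proof of Theorems B and C}

We first enlarge $\Omega$. Near a point of $\Gamma$ write $\Omega$ as $\{x_n<h(x')\}$ with $h$ Lipschitz. Replace $h$ by $h+h_0$, where $h_0\ge0$ is a small bump function over a compact part of $\Gamma$. This gives a Lipschitz domain $\Omega'\supset\Omega$. Set $\gamma_j=1$ on $\Omega'\setminus\Omega$. In this section Green functions and matching refer to $\Omega'$.

\begin{st}{Lemma 3.1.}
If \eqref{data} holds, then $\gamma_1,\gamma_2$ match on $\Omega'\setminus\overline\Omega$.
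\end{st}
\pf Let $g\in C_0^\infty(\Omega'\setminus\overline\Omega)$. Every function in $H_0^1(\Omega')$ has its trace on $\partial\Omega$ in $\cD(\Gamma)$. Replace $G_1g$ inside $\Omega$ by the $\gamma_2$-solution with the same trace. By the polarized form of \eqref{data}, the new function satisfies the weak equation that defines $G_2g$.\qed

Let $S$ be a finite union of boundaries $S_m$ of bounded Lipschitz open sets, and let $V\subset\Omega'$ be a domain. We say that $\gamma$ is \emph{Lipschitz in $V$ off $S$} if on each component of $V\setminus S$ it agrees a.e.\ with a Lipschitz function on $\R^n$. A \emph{cylinder} $Q$ is a coordinate cylinder which a Lipschitz graph divides into two Lipschitz domains $Q^+$ and $Q^-$.

\begin{st}{Lemma 3.2.}
Let $U$ be a nonempty proper open subset of $V$ with $V\cap\partial U\subset S$. Suppose that $U$ contains every domain $N\subset V$ for which $N\setminus U$ has measure zero. Then there is a cylinder $Q\Subset V$ whose graph is $S\cap Q$, with $Q^+\subset U$ and $Q^-\cap U=\emptyset$.
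\end{st}
\pf Put $Z=V\cap\partial U$, which is nonempty. Among the balls $N\Subset V$ that meet $Z$, choose one for which the number of $S_m$ meeting $Z\cap N$ is least. By minimality, each of these $S_m$ contains $Z\cap N$.

Take $p\in Z\cap N$ and $S_m\ni p$. Let $Q\subset N$ be a cylinder at $p$ with graph $S_m\cap Q$, so small that it misses every $S_l$ not containing $p$. Each of $Q^\pm$ misses $Z$, so it lies in $U$ or misses $U$. At least one lies in $U$, and by hypothesis not both do. Hence the whole graph lies in $Z$, and so in each $S_l\ni p$. By invariance of domain the graph is relatively open in each such $S_l$. Shrinking $Q$ finishes the proof.\qed

It follows that \emph{the UCP holds in $V$ if $\gamma$ is Lipschitz in $V$ off $S$}. Indeed, let $U\neq\emptyset$ be the largest open set on which a solution $u$ vanishes. Then $V\cap\partial U\subset S$. If $U\ne V$, take $Q$ from Lemma 3.2, and replace $\gamma$ on $Q^+$ by a positive Lipschitz extension of $\gamma|_{Q^-}$. Then $u$ is still a solution in $Q$. So $u=0$ in $Q$, a contradiction.

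\begin{st}{Lemma 3.3.}
Let $Q\Subset\Omega'$ be a cylinder, and let $\gamma_1,\gamma_2$ satisfy {\rm(C)} and match on $Q^+$.

{\rm(i)} Neither of $\pm(\gamma_1-\gamma_2)$ has a positive lower bound in $Q^-$ near a point $a$ of the graph.

{\rm(ii)} Let $\kappa$ vanish outside $Q^+$. If $\gamma_1+\kappa$ and $\gamma_2+\kappa$ satisfy {\rm(C)}, they match on $Q^+$.
\end{st}
\pf (i) By symmetry, suppose that $\gamma_1-\gamma_2\ge c>0$ on $Q^-\cap B$, where $B\subset Q$ is a ball centered at $a$. Let $g\in C_0^\infty(Q^+)$ and $u=G_1g$. The Dirichlet principle gives
\[
\la g,G_1g\ra=\la g,G_2g\ra\ge2\la g,u\ra-\int\gamma_2|\nabla u|^2=\la g,G_1g\ra+\int(\gamma_1-\gamma_2)|\nabla u|^2 .
\]
Hence $\int_{Q^-\cap B}|\nabla u|^2\le C\int_{\Omega'\setminus B}|\nabla u|^2$.

Let $g\ge0$ have integral $1$, and let its support shrink to $a$. By \eqref{green} and Caccioppoli's inequality, the right side and $\|u\|_{L^1}$ stay bounded. By Sobolev's inequality, $u$ stays bounded in $L^{2n/(n-2)}$ on the part of $Q^-$ near $a$. But \eqref{green} gives $\liminf u(x)\ge c|x-a|^{2-n}$ there. This contradicts Fatou's lemma.

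(ii) By density, $G_1$ and $G_2$ give the same values on $Q^+$ for each source $g+\nabla\cdot H$ with $g,H\in L^2$ vanishing outside $Q^+$. Let $g\in C_0^\infty(Q^+)$, and let $u$ be the solution for $\gamma_1+\kappa$ with source $g$. Then $u=G_1(g+\nabla\cdot\kappa\nabla u)$. So $v=G_2(g+\nabla\cdot\kappa\nabla u)$ equals $u$ on $Q^+$. Thus $\kappa\nabla u=\kappa\nabla v$, and $v$ is the solution for $\gamma_2+\kappa$ with source $g$.\qed

\begin{st}{Proposition 3.4.}
Let $\gamma_1,\gamma_2$ satisfy {\rm(C)} and be Lipschitz in $V$ off $S$. If they match on a ball in $V$, then they match on $V$.
\end{st}
\pf Consider the largest open subset of $V$ on which $\gamma_1=\gamma_2$ a.e., and let $U$ be its component containing the ball. By Lemma 2.1 the conductivities match on $U$. By Theorem A, $V\cap\partial U\subset S$. Suppose that $U\ne V$, and take $Q$ from Lemma 3.2.

The functions $\gamma_j|_{Q^-}$ are Lipschitz, and by Lemma 3.3(i) they have the same values on the graph. Extend these values to $Q^+$, constantly along the axis of $Q$, and use this extension in place of both $\gamma_j|_{Q^+}$. The new conductivities are Lipschitz in $Q$. By Lemma 3.3(ii) they match on $Q^+$. Theorem A gives $\gamma_1=\gamma_2$ on $Q^-$. So $Q\subset U$, a contradiction.\qed

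\pf[Proof of Theorem B] Let $S$ consist of $\partial\Omega$ and all the $\partial D_m$ of both conductivities. Apply Lemma 3.1 and Proposition 3.4 with $V=\Omega'$.\qed

\pf[Proof of Theorem C] Let $V$ be the component of $\Omega'\setminus(\overline D_1\cup\overline D_2)$ that contains the added region. By Lemma 3.1 and Proposition 3.4 with $S=\partial\Omega$, the conductivities match on $V$.

Suppose that $V\ne\Omega'\setminus\overline D_2$. The latter set is connected, so $\partial V$ contains a point $a\in\partial D_1\setminus\overline D_2$. Take a small cylinder $Q$ at $a$ with $Q^-=Q\cap D_1$. Then $Q^+\subset V$, so $\gamma_{0,1}(a)=\gamma_{0,2}(a)$. On $Q^-$ we have $\gamma_1-\gamma_2=\gamma_1-\gamma_{0,2}$. The jump condition in (CI) now contradicts Lemma 3.3(i).

The same argument applies with the indices exchanged. Hence $V=\Omega'\setminus\overline D_1=\Omega'\setminus\overline D_2$, which is the first assertion. Both conductivities now satisfy (CI) with the common background $\gamma_{0,1}$. The last assertion follows from the main theorem of \cite{Ik}.\qed

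\section{Summary of reconstruction procedure}

The procedure is a standard regularization by compactness; compare \cite{Ro}. Its convergence comes from Theorem B.

We use two facts from \cite[Section 2.4]{HP}. A bounded open set has Lipschitz boundary if and only if it has the $\varepsilon$-cone property for some $\varepsilon>0$. For fixed $\varepsilon$, the characteristic functions of the open subsets of a ball with this property form a compact subset of $L^1$ (Chenais' theorem).

Let $\mathcal K_m$ be the set of conductivities $\sigma=\sum_{i\le m}a_i1_{D_i}$ on $\Omega$ such that $1/m\le\sigma\le m$, each $a_i$ has supremum norm and Lipschitz constant at most $m$, and each $D_i\subset B(0,m)$ has the $(1/m)$-cone property. The sets $\mathcal K_m$ increase and are compact in $L^1(\Omega)$. Their union is the class defined by (C) and (PL).

\begin{st}{Reconstruction of the conductivity.}

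(1) Fix a sequence $\{f_l\}$ that is dense in $\cD(\Gamma)$ for the $H^{1/2}$ norm.

(2) For $N\ge1$ measure $\la\Lambda_\gamma f_l,f_l\ra$, $l\le N$, with error at most $1/N$. Call the results $E_l$.

(3) Find the least $m$ for which some $\sigma\in\mathcal K_m$ satisfies $|\la\Lambda_\sigma f_l,f_l\ra-E_l|\le1/N$ for all $l\le N$. Let $\sigma_N$ be any such $\sigma$.

(4) Use the formula $\gamma=\lim_{N\to\infty}\sigma_N$ in $L^1(\Omega)$.
\end{st}

\pf[Proof of Main Theorem] Let $\gamma\in\mathcal K_{m_0}$. Since $\gamma$ itself passes the test in (3), every $\sigma_N$ exists and lies in $\mathcal K_{m_0}$. Solutions $u,u'$ for $\sigma,\sigma'\in\mathcal K_{m_0}$ with the same trace satisfy $\|\nabla(u-u')\|\le m_0\|(\sigma-\sigma')\nabla u\|$. By dominated convergence, $\sigma\mapsto\la\Lambda_\sigma f,f\ra$ is continuous on $\mathcal K_{m_0}$.

So any limit point $\sigma$ of $\{\sigma_N\}$ has the same data as $\gamma$ on $\{f_l\}$, and by density on $\cD(\Gamma)$. Theorem B gives $\sigma=\gamma$, and compactness gives (4). The same density argument gives the uniqueness assertion.\qed

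\section{Construction of the mixed Green function}

We use H\"ormander's Carleman estimate \cite[Chapter VIII]{Ho}. Let $\varphi$ be smooth near the closure of a bounded open set $X$, and suppose that on $\overline X$
\begin{equation}\label{horm}
\nabla\varphi\ne0,\qquad\varphi''(\xi,\xi)+\varphi''(\nabla\varphi,\nabla\varphi)>0\ \text{ whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi| .
\end{equation}
Then for large $\tau$ and all $w\in H^2$ with compact support in $X$,
\begin{equation}\label{carl}
\|e^{\tau\varphi}w\|+\|e^{\tau\varphi}\nabla w\|\le C\|e^{\tau\varphi}L_jw\| .
\end{equation}
The bounded term $b_j\cdot\nabla$ is absorbed by the factor $\tau^{1/2}$ in the estimate for $\Delta$.

Suppose that \eqref{carl} holds on $Y$ for a Lipschitz weight $\chi$. By the Hahn--Banach theorem and Caccioppoli's inequality, for each $g\in L^2(Y)$ there is $v_\tau$ with
\begin{equation}\label{dual}
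L_2v_\tau=-g\ \text{ in }Y,\qquad\|e^{-\tau\chi}v_\tau\|_{L^2(Y)}+\tau^{-1}\|e^{-\tau\chi}\nabla v_\tau\|_{L^2(Y_1)}\le C\|e^{-\tau\chi}g\|
\end{equation}
for each fixed $Y_1\Subset Y$. Below, $\tau$ runs through the large integers.

We also use the following fact. Let $g\mapsto u$ be a bounded linear map from $L^2(Y)$ to $L^2(X)$, with $L_1u=0$, that annihilates $L_2C_0^\infty(Y)$. Then its kernel is a bisolution on $X\times Y$. Indeed, interior estimates bound $u(x)$ locally uniformly by $\|g\|$, so the kernel is in $L^2_{\rm loc}$.

\begin{st}{Lemma 5.1.}
For every small $\epsilon_0>0$ there is $\epsilon>0$, depending only on $\epsilon_0$, with the following property. Under {\rm(M)} there is a bisolution $F$ on $\{1/8<|x|,|y|<2,\ |z|>\epsilon_0\}$ with $F=G_2$ for $|x|>1$.
\end{st}

\pf Put $\alpha=\epsilon_0/5$ and $\beta=\alpha/33$. Choose $\epsilon$ with $\beta\log(4\epsilon)=-20$. For a unit vector $\omega$ let
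\[
p_\omega(x)=\omega\cdot x+\beta(\log|x|+|x|^2).
\]
The Hessian of $\log|x|$ has nonnegative trace on every two-plane. So $p_\omega$ satisfies \eqref{horm} on $\overline A$, except at its only critical point $-t_0\omega$, where $t_0$ does not depend on $\omega$.

We remove this point by using two weights, as in \cite{Bu}. Take a unit vector $\omega'$ with $0<|\omega-\omega'|\le\beta$. Then $p_{\omega'}>p_\omega$ near $-t_0\omega$, and $p_\omega>p_{\omega'}$ near $-t_0\omega'$. Apply \eqref{carl} with each weight to $w$ cut off near the critical point of that weight. The errors are exponentially small compared with the left side for the other weight. Adding, we obtain \eqref{carl} on $A$ for $\varphi_\omega=\max(p_\omega,p_{\omega'})$. Moreover
\[
|\varphi_\omega-\omega\cdot x|\le\alpha\ \text{ for }\tfrac18\le|x|\le5,\qquad\varphi_\omega\le6\ \text{ on }A,\qquad\varphi_\omega\le-19\ \text{ for }|x|\le4\epsilon .
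\]

Put $\varphi=\varphi_\omega$, $\chi=\varphi_{-\omega}$ and $A'=\{1/8<|x|<2\}$. For $|t|\le2$ let
\[
X=A'\cap\{\omega\cdot x>t+5\alpha\},\qquad Y=A'\cap\{\omega\cdot y<t\}.
\]
Let $g\in L^2(Y)$ have norm $1$, so that $\|e^{-\tau\chi}g\|\le e^{\tau(t+\alpha)}$. Take $v_\tau$ from \eqref{dual} on $A$. Choose $\eta\in C_0^\infty(A)$ with $\eta=1$ for $3\epsilon\le|x|\le3$. Write $[L_2,\eta]v_\tau=f_\tau+f_\tau'$, with $f_\tau$ supported in $|x|\ge3$ and $f'_\tau$ in $|x|\le3\epsilon$. Then
\[
\|f_\tau\|\le C\tau e^{\tau(t+\alpha+6)},\qquad\|f'_\tau\|\le C\tau e^{\tau(t+\alpha-19)} .
\]
Define $u_\tau=G_1f_\tau$. It solves $L_1u_\tau=0$ for $\epsilon<|x|<3$. By (M),
\begin{equation}\label{onU}
u_\tau=G_2f_\tau=G_2g-\eta v_\tau-G_2f_\tau'\qquad\text{on }U.
\end{equation}

Put $w_\tau=u_{\tau+1}-u_\tau$. The $L^2$ norm of $e^{\tau\varphi}w_\tau$ is at most $Ce^{\tau(t+3\alpha)}$ on $U$, by \eqref{onU}. The same bound holds on $\epsilon<|x|<4\epsilon$, by the bound on $f_\tau$. Multiply $w_\tau$ by a cutoff that equals $1$ for $3\epsilon\le|x|\le2$ and is supported in $\epsilon<|x|<3$. Then \eqref{carl} and Caccioppoli's inequality give
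\[
\|e^{\tau\varphi}w_\tau\|_{L^2(A')}\le C\tau e^{\tau(t+3\alpha)} .
\]
On $X$ we have $\varphi\ge t+4\alpha$ and $\chi\le-t-4\alpha$. So $u_\tau$ converges in $L^2(X)$ to a solution $u$ with $\|u\|\le C$, and \eqref{onU} gives $u=G_2g$ on $X\cap U$.

Each point of $X$ is joined to $U$ within $X$ by a segment perpendicular to $\omega$ along which $|x|$ increases. By the UCP, $u$ is determined by its values on $X\cap U$, so it is linear in $g$. If $g=L_2\phi$ with $\phi\in C_0^\infty(Y)$, then $G_2g=-\phi=0$ on $X$, so $u=0$. We obtain a bisolution on $X\times Y$ that equals $G_2$ for $x\in U$.

The bisolutions for two choices of $(\omega,t)$ agree where both are defined. To see this, use a segment perpendicular to both directions, which exists since $n\ge3$. The sets $X\times Y$ cover the required region.\qed

The next lemma is an extension theorem of Hartogs type; compare the product continuation in \cite{O1}.

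\begin{st}{Lemma 5.2.}
Let $\varphi(x)$ and $\chi(y)$ be smooth, vanish at $0$, and satisfy \eqref{horm} there. Let $\delta>0$. Let $F$ be a bisolution on an open set that contains all $(x,y)\ne(0,0)$ near $(0,0)$ with
\[
\varphi(x)+\chi(y)\ge-\delta(|x|^2+|y|^2).
\]
Then there is a bisolution near $(0,0)$ that agrees with $F$ where $\varphi+\chi>0$.
\end{st}

\pf Take a small ball $Y=B(0,R)$ and put $\kappa=\delta R^2/8$. Take $X=B(0,R')$, $R'\le R$, with $|\varphi|\le\kappa/4$ on $X$. Put $c_1=\delta R'^2/8\le\kappa$; we may assume $c_1\le\kappa/4$. Let $X'\subset B(0,R'/2)$ be a neighbourhood of $0$ on which $|\varphi|\le c_1/2$. We take it to be a cube in a chart that has $\varphi$ as a coordinate. Choose $0<\sigma\le c_1/10$ so that $\varphi>3\sigma$ somewhere in $X'$. Let $Y'\subset B(0,R/2)$ be a ball about $0$ on which $|\chi|\le\sigma$.

Let $\theta\in C_0^\infty(Y)$ equal $1$ on $B(0,R/2)$. Let $\vartheta_s(y)=\vartheta(\chi(y)-s)$, where $\vartheta$ is smooth, equals $1$ on $[0,\infty)$ and vanishes on $(-\infty,-\sigma]$. For $g\in L^2(Y')$ of norm $1$, take $v_\tau$ from \eqref{dual} and define
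\[
u_\tau(x)=\int F(x,y)\,\vartheta_{-\kappa/2}\,[L_2,\theta]v_\tau\,dy,\qquad x\in X .
\]
On the support of the integrand, $|y|\ge R/2$ and $\varphi+\chi\ge-\kappa$. So $u_\tau$ is well defined and $L_1u_\tau=0$.

Let $s\ge-\kappa/2$, and suppose that $F(x,\cdot)$ is defined on $\overline Y\cap\{\chi\ge s-\sigma\}$. Then $\int F\,L_2(\vartheta_s\theta v_\tau)\,dy=0$, which gives
\[
u_\tau(x)-\int F\vartheta_sg\,dy=\int F\,\bigl((\vartheta_{-\kappa/2}-\vartheta_s)[L_2,\theta]v_\tau-[L_2,\vartheta_s](\theta v_\tau)\bigr)\,dy .
\]
The last integrand is supported in $\chi\le s$. Hence
\begin{equation}\label{push}
\Bigl|u_\tau(x)-\int F\vartheta_sg\,dy\Bigr|\le C\tau e^{\tau(s+\sigma)} .
\end{equation}

For $R'/2\le|x|<R'$ we may take $s=-\varphi(x)-c_1$. The constant is uniform, because the points $(x,y)$ involved stay in a compact subset of the domain of $F$. Thus $e^{\tau\varphi}|u_{\tau+1}-u_\tau|\le C\tau e^{-\tau(c_1-\sigma)}$ on this shell. By \eqref{carl} and Caccioppoli's inequality,
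\[
\|e^{\tau\varphi}(u_{\tau+1}-u_\tau)\|_{L^2(X')}\le C\tau^2e^{-\tau(c_1-\sigma)} .
\]
So $u_\tau$ converges in $L^2(X')$ to a solution $u$ with $\|u\|\le C$.

Where $\varphi(x)>3\sigma$ we may take $s=-2\sigma$ in \eqref{push}, which gives $u(x)=\int Fg\,dy$. By the UCP, $u$ is linear in $g$ and vanishes for $g\in L_2C_0^\infty(Y')$. Its kernel is a bisolution on $X'\times Y'$ that equals $F$ where $\varphi>3\sigma$. For each $y\in Y'$ the set $\{x\in X'\mid\varphi(x)+\chi(y)>0\}$ is connected. So the kernel equals $F$ on it.\qed

\pf[Proof of Proposition 2.2] Take $F$ from Lemma 5.1 with $\epsilon_0=\lambda_0^{-3}$, where $\lambda_0$ is a large absolute constant. For $1/4<|x|<3/2$ let $\ell(x)$ be the infimum of those $t>0$ for which $F$ continues as a bisolution to $N\times\{t<|z|<1/8\}$, with $N$ a neighbourhood of $x$. These continuations agree, by the UCP in $y$. The function $\ell$ is upper semicontinuous, $\ell\le\lambda_0^{-3}$, and $\ell=0$ for $|x|>1$.

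\begin{st}{Claim.}
Let $\lambda\ge\lambda_0$ and $1/2\le s<1$. If $\ell\le\lambda^{-3}$ for $|x|\ge s$, then $\ell(x)\le\lambda^{-3}e^{-\lambda(|x|^2-s^2)/2}$ for $|x|\ge s$.
\end{st}

Grant the claim. Put $\lambda_{j+1}=\lambda_j^2$, $s_0=1/2$ and $s_{j+1}=s_j+\lambda_j^{-1/2}<2/3$. By induction $\ell\le\lambda_j^{-3}$ for $|x|\ge s_j$. Hence $\ell=0$ for $|x|\ge2/3$, which is the proposition.

Suppose that the claim fails. Then $\ell(x)e^{\lambda|x|^2/2}$ attains its maximum over $|x|\ge s$ at a point $x_0$ with $s<|x_0|\le1$. Put $r=\ell(x_0)\in(0,\lambda^{-3}]$, and fix $y_0=x_0+r\omega$ with $|\omega|=1$. Near $(x_0,y_0)$ the function $F$ is a bisolution on $\{\rho>0\}$, where
\[
\rho=r\log(|y-x|/r)+r\lambda(|x|^2-|x_0|^2)/2 .
\]
Write $\xi=x-x_0$, $\eta=y-y_0$, $p=\lambda x_0$ and $\omega'=\omega-rp$. For a vector $e$ put
\[
S_e(\xi)=(p\cdot\xi)(e\cdot\xi)-\tfrac12(p\cdot e)|\xi|^2 .
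\]
Define
\[
\varphi=-\omega'\cdot\xi-S_{\omega'}(\xi)+\tfrac{r\lambda}{16}|\xi|^2,\qquad\chi=\omega\cdot\eta+S_\omega(\eta)+\tfrac{r\lambda}{16}|\eta|^2 .
\]
We have $S_e(e)+S_e(\xi)=0$ when $\xi\perp e$ and $|\xi|=|e|$. So both functions satisfy \eqref{horm} at the base point.

Put $\zeta=\eta-\xi$. The functions $\rho$ and $\varphi+\chi$ have the same linear part $\omega\cdot\zeta+rp\cdot\xi$. On its kernel, $\zeta=\zeta'-r(p\cdot\xi)\omega$ with $\zeta'\perp\omega$. There the quadratic part of $\rho$ is
\[
\frac{|\zeta'|^2}{2r}-\frac r2(p\cdot\xi)^2+\frac{r\lambda}2|\xi|^2 .
\]
With $m=(\omega\cdot\xi)p-(p\cdot\omega)\xi$, which is perpendicular to $\omega$, we also have there
\[
S_\omega(\eta)-S_{\omega'}(\xi)=m\cdot\zeta'-\tfrac r2|p|^2|\xi|^2+S_\omega(\zeta).
\]
So on the kernel the quadratic part of $\rho-\varphi-\chi$ is
\[
\frac{|\zeta'-rm|^2}{2r}+\frac r2\bigl(|p|^2|\xi|^2-(p\cdot\xi)^2-|m|^2\bigr)+\frac{r\lambda}2|\xi|^2-\frac{r\lambda}{16}(|\xi|^2+|\eta|^2)-S_\omega(\zeta).
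\]
The second term is nonnegative, since $|m|\le|p\wedge\xi|$. The sum of the last two is at least $-\frac{3r\lambda}{16}|\xi|^2-C\lambda|\zeta|^2$. Also $|\zeta|\le|\zeta'-rm|+2r\lambda|\xi|$ and $r\lambda^2\le\lambda_0^{-1}$. Hence the form is positive definite on the kernel if $\lambda_0$ is large.

Consequently, for some $\delta>0$, every nearby point other than $(x_0,y_0)$ with $\varphi+\chi\ge-\delta(|\xi|^2+|\eta|^2)$ has $\rho>0$. Indeed, at such a point with $\rho\le0$ the common linear part would be $O(|\xi|^2+|\eta|^2)$. Positive definiteness would then give $\rho>0$.

Lemma 5.2 now provides a bisolution near $(x_0,y_0)$. It agrees with $F$ on $\{\rho>0\}$ near that point, since this set is locally connected. By compactness, finitely many of these bisolutions are defined on sets
\[
N\times\{z\mid z/|z|\in O_i,\ \bigl||z|-r\bigr|<\delta'\},
\]
where the open sets $O_i$ cover the unit sphere. If the neighbourhood $N$ of $x_0$ is small, they equal $F$ for $|z|>r+\delta'/2$. By the UCP they agree with each other. Thus $\ell(x_0)<r$, a contradiction.\qed

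\section{Proof of the weighted estimate}

Let $\cH_k$ be the space of harmonic polynomials in $z$ that are homogeneous of degree $k$. Put $d=d_k=k+(n-2)/2>0$, and give $\cH_k$ the norm $|h|^2=d_k\int_{S^{n-1}}h^2$. For $h\in\cH_k$ set
\[
K_ih=\partial_ih\in\cH_{k-1},\qquad P_ih=2d_kz_ih-|z|^2\partial_ih\in\cH_{k+1},\qquad R_{ij}=z_i\partial_j-z_j\partial_i .
\]
On the sphere, $2d_kz_ih=P_ih+K_ih$. Together with the orthogonality of different degrees, this gives $P_i=K_i^*$. Hence the $P_i$ commute and $\sum P_i^2=0$. Direct computation gives, on $\cH_k$,
\begin{equation}\label{alg}
[K_i,P_j]=2d\,\delta_{ij}+2R_{ji},\qquad\sum_iP_iK_i=2k(d-1),\qquad\sum_{i<j}|R_{ij}h|^2=k(k+n-2)|h|^2\le d^2|h|^2 .
\end{equation}
In particular $K_i$ and $P_i$ have norm $O(d)$.

Let $r$ be as in \eqref{r}, and let $\mathcal A=\{s-1/\lambda<|x|<2\}$. Then $r\le C\lambda^{-3}$ on $\mathcal A$. For a sequence $c=(c_k)_{k\ge0}$ of functions $c_k:\mathcal A\to\cH_k$ define
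\[
\|c\|_*^2=\sum_kd_k^{-2}\|r^{-k}c_k\|^2,\qquad(\mu c)_k=\frac{d_k}rc_k,\qquad(P_ic)_k=P_ic_{k-1},\qquad\mathcal Lc=\Delta c+2P\cdot\nabla c .
\]
Here $c_{-1}=0$, and $\nabla$, $\Delta$ act in $x$. Note that $\mathcal L=\sum(\partial_i+P_i)^2$ and $\|P_ic\|_*\le C\|\mu c\|_*$.

\begin{st}{Lemma 6.1.}
Let $c_k\in C_0^\infty(\mathcal A;\cH_k)$, and suppose that $\|r^{-k}c_k\|_{H^1}$ decays faster than every power of $k$. Then for large $\lambda$,
\[
\lambda\bigl(\|\mu c\|_*^2+\|\nabla c\|_*^2\bigr)\le C\|\mathcal Lc\|_*^2 .
\]
\end{st}

\pf Put $\nabla_k=r^{-k}\nabla r^k=\nabla-k\lambda x$ and $\Delta_k=\nabla_k\cdot\nabla_k$. The adjoint of $\nabla_k$ is $\nabla_k^*=-\nabla-k\lambda x$, and $[\nabla^*_{k,i},\nabla_{k,j}]=2k\lambda\delta_{ij}$. Therefore
\[
[\Delta_k^*,\Delta_k]=4k\lambda(\nabla_k^*\cdot\nabla_k+\nabla_k\cdot\nabla_k^*)\ge0,
\]
and so $\|\Delta_k^*u\|\le\|\Delta_ku\|$. Set
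\[
u_k=r^{-k}c_k,\qquad v_k=r^{-k-1}c_k,\qquad N_k=\|\nabla v_k\|+d_k\lambda\|v_k\|,
\]
\[
A_k=\Delta_ku_k,\qquad B_k=2P\cdot\nabla_kv_{k-1},\qquad B_k'=2K\cdot\nabla_k^*v_{k-1}.
\]
Then $r^{-k}(\mathcal Lc)_k=A_k+B_k$.

{\it Step 1: comparison of raising and lowering.} Put $4m_k=\|B_{k+1}\|^2-\|B'_{k+1}\|^2$. Write $v=v_k$, $\kappa=(k+1)\lambda$ and $Z=\nabla_{k+1}$. By \eqref{alg},
\begin{align*}
m_k&=\sum_{i,j}\la[K_i,P_j]Z_jv,Z_iv\ra+2\kappa\sum_i\|K_iv\|^2\\
&=2d\|Zv\|^2+2\sum_{i,j}\la R_{ji}Z_jv,Z_iv\ra+4\kappa k(d-1)\|v\|^2 .
\end{align*}
We have $\|Zv\|^2=\|\nabla v\|^2+\|\kappa xv\|^2+n\kappa\|v\|^2$. In the sum containing $R_{ji}$, the terms with two derivatives and the terms with two factors $x$ vanish, by antisymmetry in $i,j$. By \eqref{alg} the mixed terms of that sum are at most $2d\int|\nabla v|\,|\kappa x|\,|v|$ in absolute value. Since $2nd+4k(d-1)\ge2d^2$, we obtain
\begin{equation}\label{margin}
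m_k\ge2d\,\bigl\||\nabla v|-|\kappa x||v|\bigr\|^2+2\kappa d^2\|v\|^2\ge c\,\lambda^{-1}d_kN_k^2 .
\end{equation}

{\it Step 2: the cross term.} Let $k\ge1$. We commute $\nabla_k^*$ with $\Delta_k$, and use $\nabla_k^*r=r\nabla^*_{k-1}$ and $\nabla_k^*r^{-1}=r^{-1}\nabla^*_{k+1}$. This gives
\begin{align*}
\la A_k,B_k\ra&=2\la K\cdot\nabla_k^*u_k,\Delta_k^*v_{k-1}\ra+8k\lambda\la K\cdot\nabla_ku_k,v_{k-1}\ra\\
&=2\la K\cdot\nabla_{k-1}^*v_k,\Delta_{k+1}^*u_{k-1}\ra+8k\lambda\la K\cdot\nabla_ku_k,v_{k-1}\ra .
\end{align*}
Now $\nabla^*_{k-1}-\nabla^*_{k+1}=2\lambda x$. So $\la A_k,B_k\ra-\la B'_{k+1},\Delta^*_{k-1}u_{k-1}\ra$ equals
\[
4\lambda\la K\cdot xv_k,\Delta_{k+1}^*u_{k-1}\ra+\la B'_{k+1},(\Delta^*_{k+1}-\Delta^*_{k-1})u_{k-1}\ra+8k\lambda\la K\cdot\nabla_ku_k,v_{k-1}\ra .
\]
In the first term integrate by parts once. In the second, the operator in parentheses is of first order. Since $u_j=rv_j$, we have $\|\nabla u_j\|+d_j\lambda\|u_j\|\le C\lambda^{-3}N_j$. So each of the three terms is at most $Cd_k\lambda^{-2}N_kN_{k-1}$ in absolute value, and
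\begin{equation}\label{cross}
|\la A_k,B_k\ra|\le\|B'_{k+1}\|\,\|A_{k-1}\|+Cd_k\lambda^{-2}N_kN_{k-1}.
\end{equation}

{\it Step 3: summation.} The weights $w_k=d_k^{-2}$ satisfy $w_k^2\le w_{k-1}w_{k+1}$. So \eqref{cross} gives
\begin{align*}
w_k\bigl(\|A_k\|^2+\|B_k\|^2\bigr)\le{}&w_k\|A_k+B_k\|^2+w_{k+1}\bigl(\|B_{k+1}\|^2-4m_k\bigr)\\
&+w_{k-1}\|A_{k-1}\|^2+Cd_k^{-1}\lambda^{-2}N_kN_{k-1}.
\end{align*}
This also holds for $k=0$ without the second line, because $B_0=B_1'=0$. Sum over $0\le k\le J$. The terms $\|A_k\|^2$ and $\|B_k\|^2$ telescope, and $w_{J+1}\|B_{J+1}\|^2\to0$ as $J\to\infty$. For large $\lambda$, \eqref{margin} absorbs the errors. We obtain
\[
\lambda^{-1}\sum_kd_k^{-1}N_k^2\le C\|\mathcal Lc\|_*^2 .
\]
Finally, $\|\mu c\|_*^2=\sum\|v_k\|^2$ and $\|\nabla c\|_*^2$ are both at most $C\lambda^{-2}\sum d_k^{-1}N_k^2$.\qed

We apply the lemma to moments of $W$. Fix $x\in\mathcal A$, and write $\rho=\log(|z|/r)$ and $\omega=z/|z|$. Call a family of linear maps $h\mapsto\Xi_kh(y)$, $h\in\cH_k$, \emph{standard} if $\Xi_kh$ is a sum of a bounded number of terms
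\[
a(\rho)\,\omega^\beta\,(\partial^\alpha h)(\omega),\qquad|\alpha|,|\beta|\le2,\qquad|a|\le Cd_k^{2-|\alpha|}r^{k-2},\qquad\operatorname{supp}a\subset[0,\tfrac2{k+1}].
\]

\begin{st}{Lemma 6.2.}
Let $\Xi$ be standard, and define $\xi_k\in\cH_k$ by $\la\xi_k,h\ra=\int g\,\Xi_kh\,dy$. Then
\[
\sum_kd_k^{-2}r^{-2k}|\xi_k|^2\le Cr^{n-4}\int_{|z|>r}g^2\,dy .
\]
\end{st}
\pf Let $\Pi_k$ be the projection of $L^2(S^{n-1})$ onto degree $k$. The polynomial $\partial^\alpha h$ is harmonic of degree $k-|\alpha|$, and its norm in $L^2(S^{n-1})$ is at most $Cd_k^{|\alpha|-1/2}|h|$. Since $dy=|z|^nd\rho\,d\omega$, the Cauchy--Schwarz inequality in $\rho$ gives
\[
|\xi_k|^2\le Cd_k^2r^{2k+2n-4}\sum_{|\alpha|,|\beta|\le2}\int_0^2\|\Pi_{k-|\alpha|}(\omega^\beta g)\|^2_{L^2(S^{n-1})}\,d\rho .
\]
Sum over $k$ by Bessel's inequality.\qed

\pf[Proof of Proposition 2.3] By density we may assume $W\in C_0^\infty$. Put
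\[
\mathcal E^2=\iint_{|z|>r}r^{n-4}\bigl(|(\Delta_x+b_1\cdot\nabla_x)W|^2+|\Delta_yW|^2\bigr).
\]
It suffices to bound the left side of the proposition by $C\mathcal E^2$, since $b_2\cdot\nabla_yW$ is then absorbed for large $\lambda$.

{\it The equation for the moments.} Fix a smooth function $\vartheta$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $h\in\cH_k$ put $\chi_k=\vartheta((k+1)\rho)$ and $\Theta_kh=\chi_k\,h(y-x)$. Then
\[
\partial_{x_i}\Theta_kh=-\Theta_{k-1}\partial_ih+E_{k,i}h,\qquad E_{k,i}h=(\partial_{x_i}\chi_k)h+(\chi_{k-1}-\chi_k)\partial_ih .
\]
On $\mathcal A$ the first and second derivatives of $\log r$ are $O(\lambda)$, and $\lambda\le1/r$. Hence the four families
\[
\Delta_y\Theta_k,\qquad(d_k/r)E_{k,i},\qquad\partial_{x_i}E_{k,i},\qquad(d_k/r)^2\,1_{|z|>r}\,\Theta_k
\]
are standard, uniformly in $x$ and $\lambda$. For a function $V(x,y)$ define sequences $\mathsf MV$, $\mathsf N_iV$, $\mathsf N'V$ by
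\begin{gather*}
\la(\mathsf MV)_k,h\ra=\int V\,\Delta_y\Theta_kh\,dy,\qquad\la(\mathsf N_iV)_k,h\ra=\int\Delta_yV\,E_{k,i}h\,dy,\\
\la(\mathsf N'V)_k,h\ra=\sum_i\int\Delta_yV\,\partial_{x_i}E_{k,i}h\,dy .
\end{gather*}
Differentiation under the integral sign gives
\[
\mathsf M\partial_{x_i}V=(\partial_i+P_i)\mathsf MV-\mathsf N_iV,\qquad\sum_i\mathsf N_i\partial_{x_i}V=\sum_i\partial_i\mathsf N_iV-\mathsf N'V .
\]
Put $c=\mathsf MW$ and $e_i=\mathsf N_iW$. Using the first identity twice, we find
\[
\mathcal Lc=\mathsf M\Delta_xW+2\nabla\cdot e+P\cdot e-\mathsf N'W,\qquad\mathsf M(b_1\cdot\nabla_xW)=b_1\cdot\bigl((\nabla+P)c-e\bigr).
\]
Lemma 6.2 therefore gives
\begin{equation}\label{mom}
\|\mu e\|_*\le C\mathcal E,\qquad\|\mathcal Lc-2\nabla\cdot e\|_*\le C\bigl(\mathcal E+\|\mu c\|_*+\|\nabla c\|_*\bigr).
\end{equation}
As $W$ is smooth, its spherical harmonic coefficients decay rapidly. So $c$ and $e$ have the decay required in Lemma 6.1.

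{\it Removal of $\nabla\cdot e$.} Let $\hat c_k\in H_0^1(\mathcal A;\cH_k)$ solve $(\Delta-d_k^2r^{-2})\hat c_k=2\nabla\cdot e_k$. Test this equation with $r^{-2k-2}\hat c_k$. The weight has logarithmic gradient $O(d_k\lambda)$, which is much smaller than $d_k/r$. Hence
\[
\|r^{-k-1}\nabla\hat c_k\|+\|d_kr^{-k-2}\hat c_k\|\le C\|r^{-k-1}e_k\| .
\]
In particular $\|\mu\nabla\hat c\|_*+\|\mu^2\hat c\|_*\le C\mathcal E$.

Choose $\zeta\in C_0^\infty(\mathcal A)$ with $\zeta=1$ for $s\le|x|\le3/2$ and $|\nabla^i\zeta|\le C\lambda^i$. Put $\tilde c=\zeta\hat c$. Then
\[
\mathcal L\tilde c-2\nabla\cdot e=\zeta\mu^2\hat c+[\Delta,\zeta]\hat c+2P\cdot\nabla\tilde c .
\]
Since $d_k/r\ge C^{-1}\lambda^3$, the right side has $\|\cdot\|_*$ norm at most $C\mathcal E$, and also $\lambda^{1/2}(\|\mu\tilde c\|_*+\|\nabla\tilde c\|_*)\le C\mathcal E$. Apply Lemma 6.1 to $c-\tilde c$ and use \eqref{mom}. For large $\lambda$ the last two terms in \eqref{mom} are absorbed, and we obtain
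\begin{equation}\label{cbound}
\lambda\|\mu c\|_*^2\le C\mathcal E^2 .
\end{equation}

{\it From the moments to $W$.} Fix $x$. Write $W=W_0+W_1$, where $W_0$ and $W_1$ are the Newtonian potentials in $y$ with
\[
\Delta_yW_0=1_{|z|<r}\Delta_yW,\qquad\Delta_yW_1=1_{|z|>r}\Delta_yW .
\]
Hardy's inequality gives $\int|\nabla_yW_1|^2\le C\int_{|z|>r}|z|^2|\Delta_yW|^2$. For $|z|>r$ we have $W_0=\sum|z|^{-2d_k}Y_k(z)$ with $Y_k\in\cH_k$, and
\[
r^{n-4}\int_{|z|>r}|\nabla_yW_0|^2\,dy\le2\sum_kr^{-2k-2}|Y_k|^2 .
\]
Green's formula gives, for $h\in\cH_k$,
\[
\la c_k,h\ra=\int\Delta_yW\,\Theta_kh\,dy=-2\la Y_k,h\ra+\int_{|z|>r}\Delta_yW\,\Theta_kh\,dy .
\]
Lemma 6.2 applies to the last term and yields
\[
\sum_kr^{-2k-2}|c_k+2Y_k|^2\le Cr^{n-2}\int_{|z|>r}|\Delta_yW|^2\,dy .
\]
Combining these estimates and integrating in $x$, we get
\[
\iint_{|z|>r}r^{n-4}|\nabla_yW|^2\le C\|\mu c\|_*^2+C\iint_{|z|>r}r^{n-4}|z|^2|\Delta_yW|^2 .
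\]
By \eqref{cbound}, and since $|z|^2\le1/\lambda$ on the support of $W$, the right side is at most $C\lambda^{-1}\mathcal E^2$.\qed

\end{document}
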